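\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{A note on 1-motives and fundamental groups of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andr\'e showed that the motivic Galois group, in Nori's sense, of a $1$-motive over an algebraically closed subfield of $\C$ is its Mumford-Tate group. We extend this equality to a tannakian category which contains, along with all $1$-motives, the whole unipotent fundamental groupoids of curves of any positive genus, under explicit conditions on the Jacobian, the marked points and the Ceresa class.

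For instance, the result applies to every hyperelliptic curve whose Jacobian has Mumford-Tate group $GSp_{2g}$, with all but finitely many base points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $k$ be an algebraically closed subfield of $\C$, and let $MM(k)$ be the tannakian category of Nori motives over $k$ with rational coefficients \cite{HMS}. The Hodge realization $MM(k)\to MHS$ embeds the Mumford-Tate group $P(M)$ of a motive $M$ in its motivic Galois group $G(M)$. The \emph{Hodge-Nori conjecture} asserts that $P(M)=G(M)$. Andr\'e \cite{A} proved this on the tannakian category generated by $1$-motives. Terenzi \cite[Introduction]{Te} records that category as the largest one on which the conjecture is known.

The $1$-motive of a curve is the first layer of a much larger object. Let $C$ be a smooth projective connected $k$-curve of genus $g\geq1$, with Jacobian $J$. Let $x_1,\dots,x_n$ be distinct $k$-points of $C$, divided into a set $D$ of punctures and a nonempty set $Y$ of base points. Put $X=C-D$. We call $(X,Y)$ a \emph{marked curve}. For $y,y'\in Y$, let $\partial_{y,y'}\subset X^r$ be the union of the divisors $t_1=y$, $t_i=t_{i+1}$ and $t_r=y'$, and put
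$$\Pi_r(X,Y)=\bigoplus_{y,y'\in Y}H^r(X^r,\partial_{y,y'})\in MM(k).$$
By Beilinson's theorem (\cite[3.4]{DG}, \cite[\S4]{Go1}), these pairs have no cohomology in degree $<r$, and $H^r$ is dual to $\Q[\pi_1(X;y,y')]/I^{r+1}$ if $y\neq y'$ and to $I/I^{r+1}$ if $y=y'$. Here $I$ is the augmentation ideal, and the mixed Hodge structure is the one given by iterated integrals \cite{H1}. Thus $\Pi_1$ comes from a $1$-motive, and the $\Pi_r$ together make up the unipotent fundamental groupoid.

\subsection{} Put $H=H_1(C,\Q)$. If $g\geq2$, let $\xi_i=(2g-2)x_i-\kappa\in J(k)$ for $1\leq i\leq n$, where $\kappa$ is the canonical class. If $g=1$, let $\xi_i=x_i-x_1$ for $2\leq i\leq n$. We say that $(X,Y)$ is \emph{nondegenerate} if:

\smallskip
$(a)$ the Mumford-Tate group of $J$ is $GSp(H)$;

$(b)$ the $\xi_i$ are linearly independent in $J(k)\otimes\Q$;

$(c)$ either $g=1$, or $C$ is hyperelliptic, or the Ceresa class of $C$ is nonzero.

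\smallskip\noindent The Ceresa class is the primitive part, in $\Ext^1_{MHS}(\Q,\Lambda^3_0H(-1))$, of the Abel-Jacobi class of the cycle $C-C^-$.

\begin{thm}\label{th}
Let $(X_\alpha,Y_\alpha)$ be any collection of nondegenerate marked curves over $k$ with pairwise non-isogenous Jacobians. Let $\mathcal T$ be the tannakian subcategory of $MM(k)$ generated by all $1$-motives over $k$, all mixed Tate motives over $\Q$, and all the $\Pi_r(X_\alpha,Y_\alpha)$, $r\geq1$.

Then $P(M)=G(M)$ for every $M$ in $\mathcal T$. In other words, the Hodge realization is fully faithful on $\mathcal T$, and its essential image is stable under subobjects.
\end{thm}

\subsection{} The hypotheses involve only $J$ and finitely many Abel-Jacobi classes, while the conclusion concerns iterated integrals of all lengths. For hyperelliptic curves, the Manin-Mumford theorem \cite{R} takes care of $(b)$ when $n=1$:

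\begin{cor}
Let $C$ be a hyperelliptic curve of genus $g\geq2$ whose Jacobian has Mumford-Tate group $GSp_{2g}$. For all $y\in C(k)$ outside a finite set, all $r$ and all $1$-motives $N$, the motivic Galois group of $\Pi_r(C,\{y\})\oplus N$ is its Mumford-Tate group.
\end{cor}

This covers every curve of genus $2$ with $\End J=\Z$. By \cite{Za}, it also covers every curve $v^2=f(u)$ where $f\in\Q[u]$ has degree $d\geq5$ and Galois group $S_d$, for example $f=u^d-u-1$.

The proof shows moreover that $G(\Pi_r(X,Y))$ contains the Zariski closure of a mapping class group (the hyperelliptic one if $C$ is hyperelliptic), and that the quotient is the Galois group of a mixed Tate motive over $\Q$. For hyperbolic $X$, the nilpotency class of the unipotent radical therefore tends to infinity with $r$. For $1$-motives it is at most $2$.

\subsection{} Like Andr\'e, who followed Brylinski, we deform the motive and look at the fixed part. But the period domain is no longer a mixed Shimura variety, and we cannot build a family in which the given fiber is Hodge-generic by construction. We proceed as follows.

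$i)$ We bound $G$ from above by degenerating $C$ to a union of lines over $\Q$ (\S\S3--4). The idea comes from the work of Ihara and Nakamura on Oda's problem \cite{IN}; see \cite{HM2} for genus one.

$ii)$ We bound $P$ from below by showing that certain extensions do not split (\S\S5--6). For non-hyperelliptic curves this is a Hodge version of the $\ell$-adic density theorem of Hain and Matsumoto \cite{HM1}, which is the closest earlier result on fundamental groups. Eskandari \cite{E} also approaches Andr\'e's theorem through $\Ext^1$.

For elliptic and hyperelliptic curves, the extensions which replace the Ceresa class never split, because one of their real periods is positive. In genus one this period is a real analytic Eisenstein series, whose relation to Eichler integrals is well known (see \cite{Br}). In higher genus it is an energy integral of the kind introduced by Kawazumi \cite{Kaw} and Zhang \cite{Zh}. Goncharov \cite{Go2} describes the whole real Hodge structure on $\pi_1$ by such integrals.

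We use Andr\'e's theorem as an input. We do not obtain the conjecture for all marked curves; the obstacles are discussed in \ref{limits}.

\section{}

\subsection{} We use the same letter for a motive and its realizations. For $\Gamma\subset GL(M)$ and $i\geq1$, let $W_{-i}\Gamma$ be the group of those $\gamma\in\Gamma$ for which $\gamma-1$ lowers weights by at least $i$. The Lie algebra of a closed subgroup normalized by $P(M)$ is a mixed Hodge substructure of $\End M$. By strictness, $G(M\oplus N)\to G(M)$ maps $W_{-i}$ onto $W_{-i}$, and likewise for $P$. If $N$ is a $1$-motive, then $W_{-3}G(N)=1$.

Let $G(M|N)$ be the kernel of $G(M\oplus N)\to G(N)$, viewed as a normal subgroup of $G(M)$. It decreases when summands are added to $N$. Define $P(M|N)$ in the same way. Clearly
\begin{equation}\label{rel}
P(N)=G(N)\ \text{ and }\ G(M|N)\subset P(M|N)\ \Longrightarrow\ P(M\oplus N)=G(M\oplus N).
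\end{equation}

\begin{lemma}\label{crit}
Let $G$ be a linear algebraic $\Q$-group with unipotent radical $U$, and let $P$ be a closed subgroup which maps onto $G/U$. If $P\neq G$, there is a nonsplit extension of $\Q$ by a simple representation of $G$ which splits on $P$.
\end{lemma}

\begin{proof}
The image of $P\cap U$ in $U^{ab}$ is a proper $G/U$-submodule, so it vanishes in some simple quotient $V$. In the corresponding quotient of $G$, the image of $P$ is a complement to $V$. This quotient is thus $V\rtimes G/U$, and we take its affine representation $V\oplus\Q$.
\end{proof}

\subsection{} Let $DM(S)$ be the triangulated category of constructible motives over $S$ with rational coefficients. It has compatible Nori, Hodge and Betti realizations, which commute with the six operations \cite{Tu}.

For a number field $F\subset k$, the thick subcategory $DMT(F)$ of $DM(F)$ generated by the $\Q(j)$ has a $t$-structure whose heart is the tannakian category $MT(F)$ of mixed Tate motives. One has $\Ext^1(\Q,\Q(j))=K_{2j-1}(F)_\Q$, and the Hodge realization is given on this group by the regulator \cite[\S\S1--2]{DG}. For $j=1$ these extensions are the Kummer $1$-motives. We regard objects of $MT(F)$ as objects of $MM(k)$ through the Nori realization, which is $t$-exact on $DMT(F)$.

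\begin{lemma}\label{tate}
$i)$ For $T\in MT(F)$ there is a $1$-motive $N_T$ with $G(T|N_T)\subset W_{-3}G(T)$.

$ii)$ Theorem \ref{th} holds for the empty collection of curves.
\end{lemma}

\begin{proof}
We may assume that $\Q(1)$ is a summand of $T$. Let $G_F(T)\supset G(T)$ be the tannakian group of $T$ in $MT(F)$. Its quotient by $W_{-3}$ has the form $\Q(1)^m\rtimes\mathbf G_m$. This quotient has a faithful representation $N_T$ which is a sum of extensions of $\Q$ by $\Q(1)$. This proves $i)$.

Let $F=\Q$. The regulator $K_{2j-1}(\Q)_\Q\to\C/(2\pi i)^j\Q$ is injective: it is the logarithm for $j=1$, and Borel's theorem applies for $j>1$. So $P(T)=G(T)=G_\Q(T)$ by Lemma \ref{crit}. For a $1$-motive $N$ having $N_T$ as a summand, we get
$$G(T|N)\subset W_{-3}P(T)\subset P(T|N).$$
Since $P(N)=G(N)$ by \cite[Theorem 1.2.1]{A}, \eqref{rel} gives $ii)$.
\end{proof}

\section{}

\subsection{}\label{fam} Fix a marked curve $(X,Y)$. Nondegeneracy will not be used before \S6. We put $C$ in a family $\mathcal C$ over a smooth geometrically connected $\Q$-variety $S_0$, which parametrizes:

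\smallskip
(I) Weierstrass equations, if $g=1$, with $x_1$ as origin;

(II) binary forms of degree $2g+2$ with distinct roots, if $C$ is hyperelliptic and $g\geq2$;

(III) smooth tricanonically embedded curves, otherwise.

\smallskip\noindent Let $S\to S_0$ parametrize the choices of the remaining marked points, and let $s\in S(k)$ represent $(X,Y)$. Let $n'$ be the number of the $\xi_i$. The fibers of $S\to S_0$ have first homology $H^{n'}$.

Let $\Lambda$ be the image of $\pi_1(S(\C),s)$ in the mapping class group of $(C,x_1,\dots,x_n)$. Its quotient $\Lambda_0$ by the image of the fundamental group of the fiber is, respectively, $SL_2(\Z)$, the hyperelliptic mapping class group, or the mapping class group of $C$. The abelianization of $\Lambda_0$ is finite, and the image of $\Lambda_0$ in $Sp_{2g}(\Z)$ has finite index (\cite{AC} in case II). For a simple representation $V$ of $Sp(H)$ we have an exact sequence
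$$0\to H^1(\Lambda_0,V)\to H^1(\Lambda,V)\to\Hom_{Sp(H)}(H^{n'},V).$$
In cases I and II, $H^1(\Lambda_0,H)=0$ because a central element acts by $-1$. In case III, by Johnson's theorem, $H^1(\Lambda_0,V)$ has dimension $1$ for $V=\Lambda^3_0H$ and vanishes otherwise \cite[\S5]{H2}. The sections $\xi_i$ of the relative Jacobian have classes in $H^1(\Lambda,H)$, and these map to nonzero multiples of the projections $H^{n'}\to H$. Hence:

\smallskip
(A) $H^1(\Lambda,\Q)=0$;

(B) the classes of the $\xi_i$ form a basis of $H^1(\Lambda,H)$;

(C) $H^1(\Lambda,V)=H^1(\Lambda_0,V)$ for every other simple $V$.

\subsection{} Consider the family of projective curves
$$v^2=\prod_{i=1}^{g+1}\big((u-i)^2-t\big)$$
near $t=0$. Its total space is regular. Its special fiber consists of two projective lines over $\Q$ which cross at $g+1$ rational points. Choose $n$ smooth rational points on this fiber and extend them to sections over an \'etale neighborhood. After shrinking, we get a smooth $\Q$-curve $B$, a point $b\in B(\Q)$, and a morphism $\phi:B-b\to S$ inducing this family. This works in all three cases.

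By a \emph{base} $S'$ we mean a geometrically connected finite \'etale cover, defined over a number field, of an open subset of $S$ which contains $s$ and meets $\phi(B-b)$. We choose $s'\in S'(k)$ above $s$. By a \emph{family} over $S'$ we mean an object $\mathcal M$ of the thick tensor subcategory of $DM(S')$ generated by the cohomological motive $h(\mathcal C)$ and the $\Q(j)$, whose Betti cohomology vanishes in negative degrees. Its \emph{fiber} is the Nori motive $M=H^0(s'^*\mathcal M)$. It is the fiber of an admissible variation of mixed Hodge structure. We write $\Gamma_M\subset GL(M)$ for the Zariski closure of the monodromy.

For example, $\Pi_r(X,Y)$ is the fiber of a family over $S$, defined over $\Q$. Indeed the intersections of components of $\partial_{y,y'}$ are powers of $X$ or empty, and there is no cohomology below degree $r$.

\begin{prop}\label{fix}
Assume that $\Gamma_M$ has no nontrivial homomorphism to $\mathbf G_m$. Then $G(M)$ normalizes $\Gamma_M$, and there are a number field $F$ and $T\in MT(F)$ such that $G(M|T)\subset\Gamma_M$. For a family over $S$ defined over $\Q$, one can take $F=\Q$.
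\end{prop}

\begin{proof}
By Chevalley's theorem, $\Gamma_M$ is the stabilizer of a line in a representation of $GL(M)$. After twisting by a power of the determinant, we may take this representation to be a sum $M'$ of tensor powers of $M$. By the assumption, $\Gamma_M$ is then the pointwise stabilizer of $M'^{\,\Gamma_M}$. Let $\mathcal M'$ be the family corresponding to $M'$.

Replace $B$ by a suitable ramified cover of a neighborhood of $b$, so that $\phi$ lifts to $S'$. Everything, including the new point $b$, is defined over a number field $F$. No cover is needed if $S'=S$. Let $j:B-b\to B$ and $i:b\to B$ be the inclusions, and let $a$ be the structure map of $S'$. Adjunction gives morphisms of Nori motives over $k$
$$M'\longleftarrow H^0(a_*\mathcal M')\longrightarrow T:=H^0(i^*j_*\phi^*\mathcal M').$$
Since $\mathcal M'$ has no negative cohomology, the middle term realizes to the global monodromy invariants, $T$ realizes to the local invariants at $b$, and both arrows are injective. So $M'^{\,\Gamma_M}$ is a submotive of both $M'$ and $T$. It follows that $G(M)$ normalizes $\Gamma_M$ and that $G(M|T)\subset\Gamma_M$.

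It remains to see that $i^*j_*\phi^*\mathcal M'\in DMT(F)$. It is enough to check this for the generators $h(\mathcal C^m)$. The $m$-th fiber power of our semistable curve is log smooth over $B$, with Zariski charts. The strata of its special fiber are products of projective lines minus rational points. A regular subdivision of its fan \cite[\S10]{Kat} yields a regular proper model whose reduced special fiber has strict normal crossings. The new strata are torsors under split tori over the old ones, so their motives lie in $DMT(F)$. By proper base change and purity, $i^*j_*h(\mathcal C^m)$ is an iterated extension of twists and shifts of the motives of the closed strata. It therefore lies in $DMT(F)$.
\end{proof}

\subsection{}\label{dict} In all the families below, the variation $\Gr^WM$ comes from a faithful representation of $GSp(H)$. Thus $\Gamma_M$ is an extension of $Sp(H)$ by the unipotent group $W_{-1}\Gamma_M$, and the proposition applies.

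Every representation of the group $\Gamma_M\cdot P(M)$ is the fiber of an admissible variation. Indeed it is a subquotient of a tensor construction on $M$. The top exterior power of a stable subspace is spanned by a twisted Hodge class fixed by $\Gamma_M$. By the theorem of the fixed part \cite{SZ}, this class is Hodge at every point, so the subspace underlies a subvariation.

From now on we fix $R\geq3$ and put
$$M=\bigoplus_{r\leq R}\Pi_r(X,Y),\quad P=P(M),\quad\Gamma=\Gamma_M,\quad U=W_{-1}\Gamma,\quad\tilde G=\Gamma\cdot P.$$
The group $\Gamma$ is the Zariski closure of the image of $\Lambda$. It is connected, so it does not change when $S$ is replaced by another base. The reductive quotient of $\tilde G$ is $GSp(H)$.

\section{}

\subsection{} In order to adjoin arbitrary $1$-motives to $M$, we must show that the part of $\Gamma$ which has the Hodge type of a $1$-motive comes from $1$-motives defined over $k$.

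Consider the closed subgroups $K$ of $U$, normal in $\tilde G$, such that $\Lie(U/K)$ satisfies
\begin{equation}\label{heis}
\Gr^W_{-1}\cong H^a,\qquad\Gr^W_{-2}\cong\Q(1)^{a'},\qquad W_{-3}=0
\end{equation}
for some $a,a'$, as representations of $GSp(H)$. This class of subgroups is stable under intersection. Let $K$ be its smallest member. It contains $W_{-3}\Gamma$.

\begin{lemma}\label{one}
Over a suitable base there is a family whose fiber is a $1$-motive $N_1$, such that every element of $\Gamma_{M\oplus N_1}$ acting trivially on $N_1$ acts on $M$ through $K$.
\end{lemma}

\begin{proof}
Choose two closed points of $S_{\bar\Q}$, one in the closure of $s$ and one in $\phi(B-b)$. Write each $\xi_i$ as a difference of two line bundles of large relative degree. Over an affine neighborhood of the two points, choose two sections of each bundle, so that all the resulting divisors are reduced and pairwise disjoint in these two fibers. Shrink the neighborhood and split the divisors by a finite \'etale cover. We get a base $S'$ and two disjoint sets $Y',D'$ of disjoint sections of $\mathcal C$, such that each $\xi_i$ is represented both by a divisor supported on $Y'$ and by a divisor supported on $D'$.

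The motive $N_0=H_1(C-D',Y')$ is a $1$-motive \cite{ABV}, and it is the fiber of a family over $S'$. Call a function on $\pi=\pi_1(S'(\C),s')$ \emph{regular} if it comes from a regular function on $\Gamma_{N_0}$. The monodromy of $N_0$ is block triangular. The blocks next to the diagonal provide regular cocycles $c_i,c'_i:\pi\to H$, both representing the class of $\xi_i$. The corner block provides regular functions whose coboundaries are the cup products $\langle c'_j(\gamma),\gamma c_i(\gamma')\rangle$. The cup product of a regular cocycle $c$ with the coboundary of $h\in H$, in either order, is up to sign the coboundary of $\langle h,c(\gamma)\rangle$ or of $\langle c(\gamma),\gamma h\rangle$. So by (B), every cocycle $\Lambda\to H$ is regular on $\pi$, and the cup product of any two is the coboundary of a regular function.

Write $\Gamma/K=(\mathbf G_a^{a'}\times H^a)\rtimes Sp(H)$ in exponential coordinates, and let $(z,c,\rho)$ be the components of $\pi\to\Gamma/K$. The functions $\rho$ and $c$ are regular. The bracket on $H^a$ is $Sp(H)$-invariant, so the coboundary of $z$ is a combination of cup products of the components of $c$. Hence $z=z_0+\chi$, where $z_0$ is regular and $\chi$ is a homomorphism. This $\chi$ extends to an algebraic homomorphism on $\Gamma_0=\Gamma_{M\oplus N_0}$.

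The vector group $\Gamma_0^{ab}$ is a mixed Hodge structure. Its graded pieces are representations of $GSp(H)$ which are trivial on $Sp(H)$, so they are Tate. By \ref{dict}, a faithful representation of $\Gamma_0P(M\oplus N_0)/[\Gamma_0,\Gamma_0]$ is an admissible variation with unipotent monodromy. The monodromy representation of such a variation is a morphism of mixed Hodge structures \cite{HZ}, and so is the surjection $H_1(S',\Q)\to\Gamma_0^{ab}$. Since $H_1(S')$ has weights $-1$ and $-2$, the group $\Gamma_0^{ab}$ is a sum of copies of $\Q(1)$.

The components of $\chi$ are therefore Hodge classes in $H^1(S',\Q(1))$, that is, rational multiples of the classes of units on $S'$. Up to constants, these units are defined over a number field. Let $N_1$ be the sum of $N_0$ and of their Kummer motives. All coordinates of $\pi\to\Gamma/K$ then come from regular functions on $\Gamma_{N_1}$, which proves the lemma.
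\end{proof}

\begin{prop}\label{upper}
There is a direct sum $N$ of a $1$-motive and of an object of $MT(\Q)$ such that $G(M|N)\subset K$.
\end{prop}

\begin{proof}
Proposition \ref{fix} gives $T_0\in MT(\Q)$ and $T\in MT(F)$ with
$$G(M|T_0)\subset\Gamma,\qquad G(M\oplus N_1|T)\subset\Gamma_{M\oplus N_1}.$$
Put $N=N_1\oplus N_T\oplus T_0$. Let $x\in G(M\oplus N\oplus T)(\C)$ act trivially on $N$. By Lemma \ref{tate}, $x=x'w$, where $w\in W_{-3}$ and $x'$ acts trivially on $T$. Now $w$ acts trivially on the $1$-motive $N_1$, hence so does $x'$. By Lemma \ref{one}, $x'$ acts on $M$ through $K$. Since $x$ acts on $M$ through $\Gamma$, the element $w$ acts through $W_{-3}\Gamma\subset K$.
\end{proof}

\section{}

\subsection{} We turn to the two positivity statements. The first concerns the moduli stack $\mathcal M_{1,1}$ of elliptic curves.

\begin{lemma}\label{eis}
Let $l\geq1$, and let $\mathcal E$ be an admissible variation on $\mathcal M_{1,1}$ which is an extension of $\Q$ by $V=\mathrm{Sym}^{2l}H(j)$. If the underlying local system does not split, then no fiber of $\mathcal E$ splits.
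\end{lemma}

\begin{proof}
The class of the local system is a nonzero Hodge class in $H^1(\mathcal M_{1,1},V)$. This group is an extension of $\Q(j-1)$ by a cuspidal part whose Hodge types $(p,q)$ satisfy $|p-q|=2l+1$ \cite[\S12]{Zu}. Hence $j=1$.

On the upper half plane, $F^0H$ is spanned by $v=\tau a-b$ for a flat symplectic basis $a,b$. Identify $V$ with $\mathrm{Sym}^{2l}H$ as a real local system, with its invariant pairing. Then $F^0V=0$, and $F^{-1}V$ is spanned by $v^{2l}$. The unique section $e$ of $F^0\mathcal E$ above $1$ can be written $e_0+w(\tau)$, with $e_0$ real and flat and $w$ holomorphic. By transversality, $w'=h(\tau)v^{2l}$ for some function $h$, and by admissibility $h$ is bounded at the cusp. The section $\im w$ does not depend on $e_0$. It is therefore $SL_2(\Z)$-equivariant, and it vanishes wherever the fiber splits.

Put $q=(v\bar v/\im\tau)^l$ and $\psi=\im\langle w,q\rangle$. The section $q$ is real and equivariant, so $\psi$ is an invariant function. It has polynomial growth. Let $\Delta=4(\im\tau)^2\partial_\tau\partial_{\bar\tau}$. Then $\Delta q=l(l+1)q$, because the coordinates of $q$ are combinations of $SL_2(\mathbf R)$-translates of $(\im\tau)^{-l}$. Since $v^{2l}$ is orthogonal to all multiples of $v$, we have $\langle w',\partial_{\bar\tau}q\rangle=0$. Thus $\Delta\psi=l(l+1)\psi$.

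The Eisenstein series
$$E(\tau)=\sum_{(c,d)\neq(0,0)}\frac{(\im\tau)^{l+1}}{|c\tau+d|^{2l+2}}$$
satisfies the same equation. The Fourier expansion shows that $\psi-\lambda E$ tends to $0$ at the cusp for some real $\lambda$. By the maximum principle, $\psi=\lambda E$. As $E>0$, it remains to exclude $\lambda=0$.

If $\psi=0$, the function $\Phi=\langle w,v^l\bar v^l\rangle$ is real. It is killed by $\partial_{\bar\tau}^{l+1}$, hence also by $\partial_\tau^{l+1}$. The same orthogonality gives $\partial_\tau^{l+1}\Phi=l!\,h\,\langle v^{2l},a^l\bar v^l\rangle$, and the last factor is nonzero. So $h=0$. Then $e$ is flat and splits the local system, a contradiction.
\end{proof}

\subsection{} Let $g\geq2$ and $y\in Y$. Let $\p$ be the Malcev Lie algebra of $\pi_1(C,y)$ modulo brackets of length $4$. It is a subquotient of the dual of $M$, and $\tilde G$ acts on it by automorphisms.

\begin{lemma}\label{green}
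For every curve $C$ of genus $\geq2$, the image of $W_{-2}P$ in $\Out\p$ is nontrivial.
\end{lemma}

\begin{proof}
Let $(\varphi_j)$ be a basis of holomorphic forms with $i\int\varphi_j\wedge\bar\varphi_l=\delta_{jl}$. Let $e_j\in H^{-1,0}$ and $\bar e_j\in H^{0,-1}$ form the basis dual to $(\varphi_j,\bar\varphi_j)$. The Lie algebra $\g=\Gr^W\p_\C=\g_1\oplus\g_2\oplus\g_3$ is the truncation of the graded Lie algebra generated by $H_\C$ with the single relation $\sum[e_j,\bar e_j]=0$.

Put $\omega_1=\sum(\varphi_je_j+\bar\varphi_j\bar e_j)$. The real $2$-form
$$\Omega=\tfrac12[\omega_1,\omega_1]=\sum_{j,l}\varphi_l\wedge\bar\varphi_j\,[e_l,\bar e_j]$$
has integral zero. So $\db\partial f=-\Omega$ for a smooth function $f$ with values in $\g^{-1,-1}$, and we may assume $\bar f=-f$. The form $[\omega_1,\partial f]=[\omega_1^{0,1},df]$ is exact, so it equals $-\db\partial f_3$ for a function $f_3$ with values in $\g^{-1,-2}$. Then
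$$\omega=\omega_1+\partial f+\partial f_3$$
satisfies $d\omega+\frac12[\omega,\omega]=0$. Its holonomy is an isomorphism $\alpha:\p_\C\to\g$ inducing the identity on $\Gr^W$. It respects the Hodge filtration, by the definition of the latter through iterated integrals \cite{H1}, since $\omega$ lies in $F^0$ of the $\g$-valued forms.

The gauge transform of $\omega$ by $\exp f$ is $\omega-df+[f,\omega_1]$. Subtracting it from the flat form $\bar\omega$ leaves the closed $\g_3$-valued form
$$\eta=\db\bar f_3-\partial f_3-[f,\omega_1].$$
The periods of $\eta$ define a derivation $\delta:\g\to H_\C\to\g_3$, and
$$\bar\alpha\alpha^{-1}=1+\mathrm{ad}\,f(y)+\delta.$$
The harmonic part of $\eta$ is that of $-[f,\omega_1]$, so $\delta$ has type $(-1,-1)$. By the characterization in \cite[2.13]{CKS}, $\alpha$ is therefore Deligne's splitting. That splitting is functorial and compatible with tensor products. Hence $\alpha^{-1}\bar\alpha$ is induced by an element of $W_{-2}P(\C)$, and it suffices to show that $\delta$ is not inner.

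Choose hermitian matrices $A_1,\dots,A_g$ which do not all commute. The assignment $e_j\mapsto A_j$, $\bar e_j\mapsto-A_j$ is a representation of the untruncated graded Lie algebra, and we now read all elements through it. Real elements become antihermitian, so $f$ becomes hermitian. If $\delta=\mathrm{ad}\,u$ with $u\in\g_2$, then
$$\sum_j\tr\big(\delta(e_j)\bar e_j\big)=\tr\Big(u\sum_j[e_j,\bar e_j]\Big)=0.$$
But $\delta(e_j)=i\int\eta\wedge\bar\varphi_j=-i\sum_l\int[f,e_l]\,\varphi_l\wedge\bar\varphi_j$, so that
$$\sum_j\tr\big(\delta(e_j)\bar e_j\big)=-i\int\tr(f\Omega)=i\int\tr(f\,\db\partial f)=i\int\tr\big(\partial f\wedge(\partial f)^*\big).$$
This is positive unless the matrix function $f$ is constant. In that case the matrix form $\Omega$ would vanish. The forms $\varphi_l\wedge\bar\varphi_j$ are linearly independent, so the $A_j$ would commute.
\end{proof}

\section{}

\subsection{} We can now show that $s$ is Hodge-generic in $S$.

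\begin{prop}\label{lower}
If $(X,Y)$ is nondegenerate, then $P=\tilde G$.
\end{prop}

\begin{proof}
By $(a)$, $P$ maps onto $GSp(H)$. Let $E$ be a nonsplit extension of $\Q$ by a simple representation $V$ of $\tilde G$, and let $\mathcal E$ be the corresponding variation on $S$. By Lemma \ref{crit}, we must show that its fiber $E$ does not split as a mixed Hodge structure.

If $Sp(H)$ acts trivially on $V$, then $\Gamma$ acts trivially on $E$ by (A). So $E$ cannot split on $P$.

Assume from now on that $Sp(H)$ acts nontrivially on $V$. The theorem of the fixed part has two consequences for admissible extensions of $\Q$ by such variations $V$.

\smallskip
(R1) If the local system splits, so does the variation, since the invariants form a subvariation.

(R2) If two such extensions have isomorphic nonsplit local systems, they are isomorphic. Indeed the flat homomorphisms between them form a Hodge structure of dimension one, and the action on the quotient $\Q$ shows that it has type $(0,0)$.

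\smallskip\noindent In particular the class $c\in H^1(\Lambda,V)$ of $\mathcal E$ is nonzero.

Suppose that $V$ is a twist of $H$. By (B) and (R2), $\mathcal E$ is isomorphic to the variation attached to a section $\sum a_i\xi_i$ of the Jacobian, with integers $a_i$ not all zero. Its fiber has class $\sum a_i\xi_i\in J(\C)\otimes\Q$, which is nonzero by $(b)$.

For any other $V$, the monodromy of $\mathcal E$ factors through $\Lambda_0$ by (C).

\smallskip
\emph{Case I.} The variation is constant along the fibers of $S\to\mathcal M_{1,1}$, so it descends. Since $c\neq0$, the center of $SL_2(\Z)$ acts trivially on $V$. So $V$ is a twist of an even symmetric power of $H$, and Lemma \ref{eis} applies.

\smallskip
\emph{Case III.} Here $V$ is a twist of $\Lambda^3_0H$, and $c$ is unique up to a scalar. The Ceresa normal function is an admissible extension whose fiber at $s$ does not split, by $(c)$. By (R1) and (R2), it is isomorphic to $\mathcal E$.

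\smallskip
\emph{Case II.} We first show that $V$ has weight $-2$. For $g\geq2$, a subgroup of finite index in $Sp_{2g}(\Z)$ has no $H^1$ with values in $V$ \cite[\S16]{BMS}. So $c$ is nonzero on the kernel of $\Lambda_0\to Sp_{2g}(\Z)$. By \cite[Theorem A]{BMP}, this kernel is generated by the Dehn twists about separating curves preserved by the hyperelliptic involution. One of these twists thus acts nontrivially on $E$.

Let the branch points on one side of its curve collide. This realizes a power of the twist, up to conjugation, as the image in $\Lambda_0$ of a local monodromy along an algebraic curve mapping to $S$. The logarithm of this monodromy is zero on $\Gr^W\mathcal E$, so its relative weight filtration is $W$. By admissibility, it induces a nonzero morphism of limit mixed Hodge structures $\Q\to V(-1)$, where the limit of $V$ is pure. Hence $V$ has weight $-2$.

We show next that there is at most one such $\mathcal E$, up to isomorphism. Let $\Sigma$ be the complement in $C(\C)$ of an open disc containing the marked points. Let $\Lambda'$ be the preimage of $\Lambda_0$ in the mapping class group of $\Sigma$ relative to its boundary; it maps to $\Lambda$. Let $\mathfrak f$ be the Malcev Lie algebra of the free group $\pi_1(\Sigma)$ modulo brackets of length $4$, and let $\Gamma'$ be the Zariski closure of $\Lambda'$ in $\Aut\mathfrak f$.

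The path modules dual to $M$ are generated, under composition, by the paths inside the disc, which $\Lambda'$ fixes, and by the elements $\gamma-1$ with $\gamma\in\pi_1(\Sigma)$. Their weight filtration is obtained by giving weight $-1$ to these elements and weight $-2$ to the logarithms of the loops around the punctures. An element of the Zariski closure of $\Lambda'$ in $\Aut\mathfrak f\times GL(M)$ which is trivial on $\mathfrak f$ changes each $\gamma-1$ by an element of $I^4$. So it acts on $M$ through $W_{-3}\Gamma$, and trivially on $E$. Thus $E$ is a representation of $\Gamma'$. It is determined by a nonzero $Sp(H)$-equivariant homomorphism from the unipotent radical $U'$ of $\Gamma'$ to $V$.

The graded pieces of $\Lie U'$ lie in the spaces of symplectic derivations of degrees $1$ and $2$ of the free Lie algebra on $H$. These are $\Lambda^3_0H\oplus H$ and $V_{2,2}\oplus\Lambda^2H$, where $V_{2,2}$ is the simple module attached to the partition $(2,2)$ \cite[\S6]{Mo}. The kernel of $\Lambda'\to\Lambda_0$, which pushes and rotates the disc, fills the summands $H$ and $\Lambda^2H$, and it acts trivially on $E$. Since $V$ has even weight, $V\cong V_{2,2}$ as an $Sp(H)$-module, and the homomorphism $U'\to V$ is unique up to a scalar. Uniqueness of $\mathcal E$ now follows from (R2).

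It remains to find one such extension which does not split on $P$. Let $O$ be the image of $\tilde G$ in $\Out\p$. A lift to $\Lambda$ of the hyperelliptic involution centralizes the image of $\Gamma$ in $O$, and acts trivially on $\tilde G/\Gamma$. It acts by $-1$ on $\Gr^W_{-1}\Lie O$, which is therefore zero. So $O=V_0\rtimes GSp(H)$, with $V_0$ of weight $-2$. The module $V_0$ is a subquotient of $\Hom(H,\Gr^W_{-3}\p)$. It has no $Sp(H)$-invariants, because $\Gr^W_{-3}\p$ is the simple module $V_{2,1}$. By Lemma \ref{green}, $W_{-2}P$ has nonzero image in some simple quotient $V'$ of $V_0$. The affine representation of $V'\rtimes GSp(H)$ is the required extension.
\end{proof}

\section{}

\subsection{} We prove Theorem \ref{th} by induction on the number of curves, which we may assume finite. Lemma \ref{tate} starts the induction. Let $M$ be as in \ref{dict} for the last curve. Let $N$ be a direct sum of a $1$-motive, an object of $MT(\Q)$, and motives $\Pi_r$ of the other curves. We enlarge $N$ so that $G(M|N)\subset K$, by Proposition \ref{upper}. By \eqref{rel}, it is enough to show that $K\subset P(M|N)$.

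By Proposition \ref{lower}, $U\subset P$ and $P(M|N)$ is normal in $\tilde G$. Put
$$\mathfrak u=\Lie\big(U/(U\cap P(M|N))\big).$$
We must check that $\mathfrak u$ satisfies \eqref{heis}. Let $V$ be a simple constituent of $\mathfrak u$. It is a representation of $GSp(H)=P(H)$ of negative weight. By Goursat's lemma, $P/P(M|N)$ is a quotient of $P(N)$. So the Hodge structure $V$ occurs in $\End N'$ for one of the summands $N'$ of $N$.

If $N'$ is a $1$-motive, the Hodge types of $V$ are among $(-1,0)$, $(0,-1)$, $(-1,-1)$, so $V$ is $H$ or $\Q(1)$. If $N'$ is mixed Tate, $V$ is Tate.

Suppose that $N'$ comes from another curve, with homology $H'$, and that $V$ is not Tate. The adjoint Mumford-Tate group of $V$ is then identified with both $PGSp(H)$ and $PGSp(H')$. All automorphisms of $PGSp_{2g}$ are inner, so this identification is induced by a similitude $H\to H'$. It matches the Hodge cocharacters up to a central cocharacter. The latter is trivial, since $H$ and $H'$ have the same Hodge types. The two Jacobians would then be isogenous, which is excluded.

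Thus every constituent of $\mathfrak u$ is $H$ or Tate. By (A), $\Gamma$ has no quotient $\mathbf G_a$, so $\mathfrak u^{ab}$ has no Tate constituent. Hence $\Gr^W\mathfrak u$ is generated in weight $-1$. It vanishes in weight $-3$, so $W_{-3}\mathfrak u=0$. This is \eqref{heis}, and the theorem follows. \qed

\subsection{}\label{limits} One would like the equality $P=G$ for the groupoid of every marked curve, and we do not prove this. Condition $(c)$ does not follow from $(a)$: see \cite{X} for examples in genus $3$. When $(b)$ or $(c)$ fails, extensions which were governed by commutators may become new generators, and our argument says nothing about them.

In genus $0$ the problem already contains an open question of irrationality. Let $\zeta$ be a primitive $m$-th root of unity. The groupoid of $\mathbf G_m-\mu_m$, with tangential base points, yields extensions of $\Q$ by $\Q(2)$ with periods $\mathrm{Li}_2(\zeta^a)$ \cite[\S5]{DG}. The real parts of these periods lie in $\pi^2\Q$. So a rational relation among the numbers $\im\mathrm{Li}_2(\zeta^a)$, for $a$ prime to $m$ and $0<a<m/2$, gives an extension which splits in $MHS$. If it split in $MM(\bar\Q)$, the relation would persist under Galois conjugation, and the nonvanishing of the $L(2,\chi)$ would force it to be trivial. The Hodge-Nori conjecture for these motives therefore implies Milnor's conjecture \cite{Mi} that these numbers are linearly independent over $\Q$.

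\end{document}
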